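\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{obse}[theo]{Observation}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{opprob}{Open Problem}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hgt}{\operatorname{ht}}

\title{The Exact Threshold for SAT with Bounded Occurrences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f(k)$ be the largest $s$ such that every CNF formula with exactly $k$ literals per clause and at most $s$ occurrences per variable is satisfiable. With one more occurrence, satisfiability becomes NP-complete. The asymptotics of $f$ are known, but its value was known only for $k\le 4$, and it was open whether $f$ is computable. We prove that
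\[
f(k)=\Big\lfloor\, \max_{1\le z\le 2}\,(2-z)(1+z+\dots+z^{k-1})\Big\rfloor
\]
for every sufficiently large $k$. In particular $f$ is computable. For these $k$ the threshold is attained by minimal unsatisfiable formulas with one more clause than variables, which answers a second open question for all but finitely many $k$.

The right-hand side is a lower bound on $f(k)$ for every $k\ge3$. Together with upper bounds computed by Hoory and Szeider, this gives $f(7)=17$, $f(8)=29$ and $f(9)=51$.

The lower bound comes from a new local criterion for satisfiability. The upper bound comes from a construction of binary trees and a Diophantine estimate which keeps the above maximum away from the next integer.
\end{abstract}

\section{Introduction}

A \emph{clause} is a set of literals over distinct Boolean variables, and a \emph{CNF formula} is a finite set of clauses. We speak of a \emph{$(k,s)$-CNF formula} if all clauses have size exactly $k$ and no variable appears in more than $s$ of them. The subject of this paper is the function
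\[
f(k):=\max\{s:\text{all $(k,s)$-CNF formulas are satisfiable}\}.
\]
Hall's theorem gives $f(k)\ge k$, and $f(3)=3$ by a result of Tovey \cite{T}. Kratochv\'il, Savick\'y and Tuza \cite{KST} introduced $f$ and proved that it marks a jump in complexity: for each $k\ge3$, deciding the satisfiability of $(k,f(k)+1)$-CNF formulas is NP-complete.

They also derived $f(k)\ge\lfloor 2^k/(ek)\rfloor$ from the Lov\'asz Local Lemma. After upper bounds by Savick\'y and Sgall \cite{SS} and by Hoory and Szeider \cite{HS2}, Gebauer \cite{G} showed that $2^k/k$ is the right order of magnitude. Her formulas come from the binary trees with which she refuted the strongest form of Beck's Neighborhood Conjecture. The leading constant was found soon afterwards.

\begin{theo}[Gebauer, Szab\'o and Tardos \cite{GST}]
$\displaystyle\Big\lfloor\frac{2^{k+1}}{e(k+1)}\Big\rfloor\le f(k)\le\Big(\frac2e+O\Big(\frac1{\sqrt k}\Big)\Big)\frac{2^k}{k}$.
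\end{theo}

\noindent
By a finer analysis of the Moser--Tardos algorithm, Harris \cite{H} raised the lower bound to
\begin{equation}\label{eq:harris}
f(k)\ge\Big\lfloor \frac{2^{k+1}(1-1/k)^k}{k-1}-\frac2k\Big\rfloor .
\end{equation}
These results do not locate the jump. Exact values have been known only for $k\le 4$. Moreover, no bound was available on the size of a smallest unsatisfiable $(k,s)$-CNF formula, so that even exhaustive search could not be used to find $f(k)$.

\begin{opprob}[see \cite{HS1,G,GST,ZPS}]\label{op:comp}
Is $f$ computable?
\end{opprob}

Our first theorem gives a formula for $f$. Put
\[
g(z):=(2-z)(1+z+\dots+z^{k-1}),\qquad \sigma_k:=\max_{1\le z\le2}g(z).
\]

\begin{theo}\label{theo:main}
For every sufficiently large $k$ we have $f(k)=\lfloor\sigma_k\rfloor$.
\end{theo}

\noindent
The number $\lfloor\sigma_k\rfloor$ can be computed with Sturm's theorem, and changing finitely many values does not affect computability. So Open Problem \ref{op:comp} has a positive answer.

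\begin{coro}
The function $f$ is computable.
\end{coro}

One half of Theorem \ref{theo:main} needs no assumption on the size of $k$.

\begin{theo}\label{theo:lower}
For every $k\ge3$ we have $f(k)\ge\lfloor\sigma_k\rfloor$.
\end{theo}

\noindent
Behind this bound is a criterion which allows clauses of different sizes.

\begin{theo}\label{theo:criterion}
Let $1.69\le z<2$ and let $F$ be a CNF formula without the empty clause. If
\[
\sum_{C\in F:\ x\in C\text{ or }\bar x\in C}\ \frac1{z^{|C|}-1}\ \le\ \frac{2-z}{z-1}
\]
for every variable $x$, then $F$ is satisfiable.
\end{theo}

\paragraph{Connection to MU(1) and to trees}
The class MU(1) consists of the minimal unsatisfiable formulas which have one more clause than variables. Let $f_1(k)$ be the largest $s$ for which MU(1) contains no $(k,s)$-CNF formula. Hoory and Szeider \cite{HS1} showed that $f_1$ is computable and computed it for $k\le9$. Of course $f(k)\le f_1(k)$.

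\begin{opprob}[see \cite{G,GST}]\label{op:mu}
Is $f(k)=f_1(k)$?
\end{opprob}

The following table compares their values with the old and new lower bounds.
\begin{center}
\begin{tabular}{l|ccccccc}
$k$ & 3&4&5&6&7&8&9\\ \hline
Hall's theorem or \eqref{eq:harris} & 3&4&5&8&14&24&44\\
$\sigma_k$ (rounded) & 3&4.33&6.61&10.54&17.39&29.47&51.02\\
$f_1(k)$ & 3&4&7&11&17&29&51
\end{tabular}
\end{center}

\begin{coro}
We have $f(7)=17$, $f(8)=29$ and $f(9)=51$. Moreover, $f(5)\in\{6,7\}$ and $f(6)\in\{10,11\}$.
\end{coro}

For large $k$ we use the trees of \cite{G}, with the parameters as in \cite{GST}. A \emph{$(k,s)$-tree} is a finite binary tree in which all leaves have depth at least $k$ and no node has more than $s$ leaf descendants within distance $k$. Give each inner node its own variable and label its two children with the two literals. For every leaf, the last $k$ labels on its branch form a clause. The resulting $(k,s)$-CNF formula is unsatisfiable, since following the false literals from the root leads to a violated clause. For a minimal tree the formula lies in MU(1). Thus, by \cite{G} and \cite[Theorem 1.4]{GST},
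\begin{equation}\label{eq:tree}
\text{if a $(k,s)$-tree exists, then } f(k)\le f_1(k)<s .
\end{equation}

\begin{theo}\label{theo:upper}
For every sufficiently large $k$ there is a $(k,\lfloor\sigma_k\rfloor+1)$-tree.
\end{theo}

\noindent
Theorems \ref{theo:lower} and \ref{theo:upper}, combined with \eqref{eq:tree}, give Theorem \ref{theo:main} and the following.

\begin{coro}\label{coro:mu}
For every sufficiently large $k$ we have $f(k)=f_1(k)$, and a $(k,s)$-tree exists if and only if $s>\sigma_k$.
\end{coro}

\noindent
By \cite[Theorem 1.7]{GST}, the chairman wins Doerr's European Tenure Game \cite{D} with $k$ rungs and $s$ faculty members exactly when a $(k,s)$-tree exists. So Corollary \ref{coro:mu} also determines the winner of this game for large $k$.

We have not estimated how large $k$ must be. The value of $f(k)$ and Open Problem \ref{op:mu} remain unsettled for $k=5,6$ and for finitely many $k\ge10$. Accordingly, the algorithm for $f$ contains a finite table which we do not supply.

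\paragraph{Related ideas}
The proof of Theorem \ref{theo:criterion} compares weighted counts inductively, in the spirit of Rosenfeld \cite{R} and of Wanless and Wood \cite{WW}. Its weights favor making a frequent literal false, an idea from \cite{GST} (see also \cite{BKS}), and they are built from sums over the clauses containing a literal, much as in \cite{H}. To this we add a relaxation in which a literal and its negation may both be true, and a penalty for pairs of clauses which rely on one common literal. Describing trees by the distances to their leaves goes back to \cite{HS1,G,GST}. Exponential weights with a base below $2$ appear in Miller's criterion for subshifts \cite{M}. Our Diophantine estimate uses the known principle that linear forms in logarithms admit better lower bounds when the numbers are close to $1$; see \cite{LMN}.

\paragraph{Notation}
We write $\log$ for the logarithm to base 2 and $\ln$ for the natural one. Binary trees are rooted, and each inner node has two children. We abbreviate $S\cup\{a\}$ and $S\setminus\{a\}$ by $S+a$ and $S-a$, and put $[i]_z:=1+z+\dots+z^{i-1}$.

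Since $g(z)=2+z+\dots+z^{k-1}-z^k$, Descartes' rule shows that $g'$ has exactly one positive root $\alpha$. For $k\ge4$ we have $1<\alpha<2$ and $\sigma_k=g(\alpha)$. With
\[
A(z):=z-k(2-z)(z-1),
\]
a direct calculation gives
\begin{equation}\label{eq:alpha}
g'(z)=\frac{1-z^{k-1}A(z)}{(z-1)^2},\qquad \alpha^{k-1}A(\alpha)=1,\qquad \sigma_k=\frac{k(2-\alpha)^2}{A(\alpha)} .
\end{equation}

\paragraph{Organization of this paper}
Section \ref{sec:lower} contains the proofs of Theorems \ref{theo:lower} and \ref{theo:criterion}. Section \ref{sec:upper} contains the construction for Theorem \ref{theo:upper}. The Diophantine estimate used there is proved in the appendix.

\section{Satisfying formulas with few occurrences per variable}\label{sec:lower}

Fix a real $z$ with $\frac32\le z<2$ and a CNF formula $F$ without the empty clause. Set
\[
\beta:=\frac1z,\qquad q:=1-\beta,\qquad \varepsilon:=\beta-q,\qquad \theta:=2q=1-\varepsilon,\qquad \kappa:=\frac{\beta\varepsilon}{q}.
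\]
Then $0<\varepsilon\le\frac13\le q<\frac12<\beta$ and $\varepsilon\le\kappa\le\beta$. For a clause $C$ and a literal $\ell$ let
\[
\mu_C:=\frac{\beta^{|C|}}{1-\beta^{|C|}}=\frac1{z^{|C|}-1},\qquad \mu_\ell:=\sum_{C\in F:\ \ell\in C}\mu_C .
\]
We deduce both theorems from the next lemma.

\begin{lemm}\label{lemm:sat}
The formula $F$ is satisfiable provided that
\begin{itemize}
\item[(i)] $q(2+\mu_\ell+\mu_{\bar\ell})\le1$ for every literal $\ell$, and
\item[(ii)] $\kappa(1+\mu_{\bar\ell})\le q(1+\mu_\ell)$ for every literal $\ell$ which lies in at least two clauses.
\end{itemize}
\end{lemm}

\begin{proof}[Proof of Theorem \ref{theo:criterion}]
In terms of $z$ the two conditions read
\[
\mu_\ell+\mu_{\bar\ell}\le\frac{2-z}{z-1}\qquad\text{and}\qquad \frac{1+\mu_{\bar\ell}}{1+\mu_\ell}\le\frac{(z-1)^2}{2-z}.
\]
The first is our hypothesis. It gives $1+\mu_{\bar\ell}\le1/(z-1)$. This implies the second, because $2-z\le(z-1)^3$ for $z\ge1.69$.
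\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:lower}]
A $(k,s)$-CNF formula satisfies (i) whenever $s\le g(z)$. For $k\ge8$ we have $A(1.69)<0$, so $\alpha>1.69$ by \eqref{eq:alpha}, and Theorem \ref{theo:criterion} applies with $z=\alpha$. For $k=7$ we use $g(1.7)>17$, and for $k=6$ we use $g(1.69)>10$.

For $k=5$ and $s=6$ take $z=1.65$, where $g(z)>6$. A literal $\ell$ lying in at least two clauses satisfies
\[
\frac{1+\mu_{\bar\ell}}{1+\mu_\ell}\le\frac{z^5+3}{z^5+1}<1.16<\frac{(z-1)^2}{2-z},
\]
so Lemma \ref{lemm:sat} applies. For $k=3,4$ we have $\lfloor\sigma_k\rfloor=k$, and Hall's theorem suffices.
\end{proof}

\subsection{Proof of Lemma \ref{lemm:sat}}

A \emph{state} is a set $S$ of literals, thought of as the true ones. It may contain both literals of a variable. Let $G\subseteq F$. We say that $S$ \emph{hits} $G$ if it meets every clause of $G$. A literal $y$ is \emph{crowded} in $S$, with respect to $G$, if there are distinct $D,D'\in G$ with
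\[
D\cap D'=\{y\}\qquad\text{and}\qquad S\cap(D\cup D')\subseteq\{y\}.
\]
Define
\[
w_G(S):=\begin{cases}\theta^{\,\#\{\text{crowded literals}\}}&\text{if $S$ hits $G$,}\\ 0&\text{otherwise.}\end{cases}
\]
Adding a literal to $S$, or deleting a clause from $G$, cannot decrease $w_G(S)$.

We sum $w_G$ against product measures on the states. Each variable is put into one of four \emph{modes}. If its literals are $\ell$ and $\bar\ell$, the modes give the following masses to the possible values of $S\cap\{\ell,\bar\ell\}$. The empty set always has mass zero.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|ccc}
 & $\{\bar\ell\}$ & $\{\ell\}$ & $\{\ell,\bar\ell\}$\\ \hline
idle & $0$&$0$&$1$\\
mode $\ell$ & $\beta(1+\mu_\ell)$&$0$&$q(1+\mu_\ell)$\\
mode $\bar\ell$ & $0$&$\beta(1+\mu_{\bar\ell})$&$q(1+\mu_{\bar\ell})$\\
Boolean & $\beta(1+\mu_\ell)$&$\beta(1+\mu_{\bar\ell})$&$0$
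\end{tabular}
\end{center}
The numbers $\mu_\ell$ always refer to the whole formula $F$. Given a mode for each variable, let $m(S)$ be the product of the masses, and let $Z_G:=\sum_S m(S)w_G(S)$.

\begin{prop}\label{prop:mono}
Let $G\subseteq F$ and let $\ell$ be a literal of a variable $x$. Fix arbitrary modes for all other variables, and indicate the mode of $x$ by a superscript. Then
\[
Z_G^{\rm idle}\le Z_G^{\ell}\le Z_G^{\rm Boolean}.
\]
\end{prop}

This implies Lemma \ref{lemm:sat}. Indeed, $Z_F>0$ when all variables are idle. Switching them one at a time, we get $Z_F>0$ when all are Boolean. Then some state with exactly one literal of each variable hits $F$.

\begin{proof}[Proof of Proposition \ref{prop:mono}]
We use induction on $|G|$. The table and (i) give
\[
Z_G^{\rm Boolean}=Z_G^\ell+Z_G^{\bar\ell}-q(2+\mu_\ell+\mu_{\bar\ell})Z_G^{\rm idle}\ \ge\ Z_G^\ell+\big(Z_G^{\bar\ell}-Z_G^{\rm idle}\big).
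\]
So the second inequality follows from the first one for $\bar\ell$, and only the first needs proof.

From now on $x$ is in mode $\ell$, and $m$ and $Z$ refer to this choice of modes. Since $\sum_S m(S)w_G(S+\ell)=(1+\mu_\ell)Z_G^{\rm idle}$, we have to show that
\begin{equation}\label{eq:goal}
\sum_S m(S)\big(w_G(S+\ell)-w_G(S)\big)\le\mu_\ell Z_G .
\end{equation}
We will charge the left-hand side to the clauses $D$ containing $\ell$, so that $D$ pays at most $\mu_DZ_G$.

For $D\in G$ let $T$ be a random subset of $D$ containing each literal independently with probability $q$. Put $r_D(S):=\mathbb E\,w_{G-D}(S\cup T)$ and
\[
c_D(S):=\begin{cases}
1&\text{if }S\cap D=\emptyset,\\
\kappa&\text{if }S\cap D=S\cap D'=D\cap D'=\{y\}\text{ for some $y$ and some }D'\in G-D,\\
0&\text{otherwise.}
\end{cases}
\]
For $K\subseteq D$ let $\cS(D,K)$ be the set of states $S$ such that $S\cap K=\emptyset$ and $S\cup K$ hits $G-D$.

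\medskip\noindent
{\bf Claim 1:} $\displaystyle\sum_{S\in\cS(D,K)}m(S)c_D(S)r_D(S)\le\beta^{|D|}Z_{G-D}$.

\smallskip\noindent
Call a literal $y\in D$ \emph{sure} if its variable is idle or in mode $\bar y$. Sure literals belong to every state of positive mass. Let $D^*$ be the set of the other literals of $D$. The variable of a literal $y\in D^*$ is Boolean or in mode $y$, and in both cases $\{\bar y\}$ has mass $\beta(1+\mu_y)$. Adding $y$ with probability $q$ turns this mass into $\beta$ times the masses of mode $y$. Hence
\begin{equation}\label{eq:relax}
\sum_{S:\ S\cap D^*=\emptyset}m(S)r_D(S)=\beta^{|D^*|}Z'_{G-D}\le\beta^{|D^*|}Z_{G-D},
\end{equation}
where $Z'$ is obtained by putting the variable of each $y\in D^*$ into mode $y$. The inequality is the induction hypothesis for $G-D$, applied to one variable at a time.

If $D$ has two or more sure literals, the sum in the claim is zero. If it has exactly one, \eqref{eq:relax} bounds the sum by $\kappa\beta^{|D|-1}Z_{G-D}$, which suffices as $\kappa\le\beta$. So assume $D^*=D$.

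The terms with $S\cap D=\emptyset$ occur on the left of \eqref{eq:relax}. We match the remaining terms with further terms of \eqref{eq:relax}. Let $S\in\cS(D,K)$ have positive mass and fall under the second case in the definition of $c_D$, with literal $y$ and clause $D'$. Put $S':=S-y+\bar y$, so that $S'\cap D=\emptyset$. Since $y\notin K$, the set $S'\cup K$ misses $D'$. Thus $S'\notin\cS(D,K)$.

The map $S\mapsto S'$ is injective. To see this, note first that $S'$ and $y$ determine $S$, because the mode allows only one value containing $y$. Now suppose that $S_1,S_2$ have the same image $S'$, with literals $y_1\ne y_2$ and clauses $D_1',D_2'$. Then $S_1\subseteq S'+y_1$ and $y_1\notin D_2'$. So $S_1\cup K$ misses $D_2'$, a contradiction.

Finally, conditioning on $y\in T$ shows that $r_D(S')\ge q\,r_D(S)$. The ratio $m(S)/m(S')$ is either $q/\beta$ or $(1+\mu_{\bar y})/(1+\mu_y)$. It is at most $q/\kappa$, by $\kappa\le\beta$ in the first case and by (ii) in the second. Therefore $\kappa\, m(S)r_D(S)\le m(S')r_D(S')$, and Claim 1 follows from \eqref{eq:relax}.

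\medskip\noindent
{\bf Claim 2:} $\beta^{|D|}Z_{G-D}\le\mu_DZ_G$.

\smallskip\noindent
Suppose that $w_{G-D}(S)>w_G(S)$. Then $S\in\cS(D,\emptyset)$. If $S$ misses $D$, the difference is at most $r_D(S)$. Otherwise some literal $y$ is crowded only because of pairs which include $D$. Then $S\cap D=\{y\}$, so $y$ is unique, and $c_D(S)=\kappa$. The difference is now $\varepsilon w_{G-D}(S)\le\kappa r_D(S)$. By Claim 1 we get $Z_{G-D}-Z_G\le\beta^{|D|}Z_{G-D}$, which rearranges to Claim 2.

\medskip\noindent
{\bf Claim 3:} If $\ell\notin S$ and $S+\ell$ hits $G$, then
\[
w_G(S+\ell)-w_G(S)\le\sum_{D\in G:\ \ell\in D}c_D(S)r_D(S).
\]

\noindent
Write $W:=w_G(S+\ell)$. Let $j$ be the number of literals which, with respect to $G$, are crowded in $S$ but not in $S+\ell$. For a clause $D\ni\ell$, we distinguish whether $\ell\in T$ and obtain
\begin{equation}\label{eq:r}
r_D(S)\ge qW,\qquad\text{and}\qquad r_D(S)\ge(q+\beta\theta^j)W\ \text{ if $S$ hits $G-D$.}
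\end{equation}
Consider one of the $j$ literals $y$ and a pair $D,D'$ which makes it crowded in $S$. Then $y\ne\ell$, and exactly one of the two clauses, say $D$, contains $\ell$. As $S+\ell$ meets $D'$, we have $y\in S$. Hence $S\cap D=\{y\}$ and $c_D(S)=\kappa$. In this way we obtain $j$ distinct clauses which meet $S$. They contribute at least $j\kappa qW=j\beta\varepsilon W$ to the sum.

Let $\cN$ be the set of clauses of $G$ missed by $S$. Each of them contains $\ell$ and has $c_D(S)=1$. If $\cN\neq\emptyset$, we must show that the sum is at least $W$. We use $\theta^j+j\varepsilon\ge1$.

\smallskip\noindent
{\bf (a)} $\cN=\emptyset$. The left-hand side is $(1-\theta^j)W$, and we may assume $j\ge1$. By \eqref{eq:r} and the convexity of $i\mapsto\theta^i$, the sum divided by $W$ is at least
\[
j\kappa(q+\beta\theta^j)=j\beta\varepsilon(1+2\beta\theta^{j-1})\ge j\varepsilon\,\frac{1+\theta^{j-1}}2\ge\varepsilon\sum_{i=0}^{j-1}\theta^i=1-\theta^j.
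\]
{\bf (b)} $|\cN|=1$. By \eqref{eq:r} the sum is at least $(q+\beta\theta^j+j\beta\varepsilon)W\ge W$.

\smallskip\noindent
{\bf (c)} $|\cN|=2$, and the two clauses share only $\ell$. Then $\ell$ is crowded in $S+\ell$, and it ceases to be so when either clause is deleted. So each of the two has $r_D(S)\ge qW/\theta=W/2$. (This case is the reason for the penalty $\theta$.)

\smallskip\noindent
{\bf (d)} $|\cN|=2$, and the two clauses share a literal $y\ne\ell$. Then $w_G(S+y)\ge\theta^jW$. The event that $\ell\notin T$ and $y\in T$ has probability $\beta q$. So the sum is at least
\[
(2q+2\beta q\theta^j+j\beta\varepsilon)W\ge\big(2q+q(\theta^j+j\varepsilon)\big)W\ge3qW\ge W.
\]
{\bf (e)} $|\cN|\ge3$. The sum is at least $3qW\ge W$. This proves Claim 3.

\medskip
Only states as in Claim 3 contribute to the left-hand side of \eqref{eq:goal}, and they lie in $\cS(D,\{\ell\})$ for every $D\in G$ containing $\ell$. By the three claims, that side is at most $\sum_{D\in G:\,\ell\in D}\mu_DZ_G\le\mu_\ell Z_G$.
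\end{proof}

\section{Constructing trees just above the threshold}\label{sec:upper}

From now on $k$ is large, and all implied constants are absolute. Let
\[
s:=\lfloor\sigma_k\rfloor+1,\qquad \eta:=s-\sigma_k>0,\qquad I:=[2-10/k,\,2].
\]
On $I$ we have $z^i=\Theta(2^i)$ for $0\le i\le k$, and $A'(z)=(1+o(1))k$. Moreover, $A(2-c/k)=2-c+O(1/k)$ for $0\le c\le10$. So \eqref{eq:alpha} gives
\[
\alpha=2-\frac{2+o(1)}k,\qquad s=\Big(\frac2e+o(1)\Big)\frac{2^k}k .
\]
The function $A(z)-z^{1-k}$ vanishes at $\alpha$ and has derivative at least $k/2$ on $I$. By \eqref{eq:alpha} it follows that $|g'(z)|\ge2^{k+1}|z-\alpha|$ on $I$, and hence
\begin{equation}\label{eq:surplus}
s-g(z)\ge\eta+2^k(z-\alpha)^2\qquad(z\in I).
\end{equation}
We also need to know that $\eta$ is not extremely small. This is shown in the appendix.

\begin{lemm}\label{lemm:gap}
$\eta\ge2^{-O(k\log k)}$.
\end{lemm}

\subsection{Chips and weights}

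We grow a tree from the root. Nodes hold \emph{chips}, each of which has an \emph{age}, and the root holds none. A node holding a chip of age $k$ is a leaf. At any other node we perform a \emph{step}: we may add new chips of age $0$, up to a total of $s$ chips, and then we distribute all chips between two children and increase all ages by one.

If this process ends, the result is a $(k,s)$-tree. Indeed, each leaf has a chip of its own which has passed through its $k$ nearest ancestors, and at most $s$ chips pass through any node.

For $z\in I$, the \emph{$z$-weight} of a chip of age $i$ is $[i]_z/[k]_z$. For $1\le i<k$ it is $\Theta(2^{i-k})$ and strictly decreasing in $z$. Let $W_z(v)$ be the total $z$-weight at the node $v$.

\begin{obse}\label{obse:weights}
Let $v$ be a node which is not a leaf.
\begin{itemize}
\item[(i)] If we fill $v$ up to exactly $s$ chips, its children have total $z$-weight $zW_z(v)+s/[k]_z$. For $W_z(v)=1$ this equals $2+(s-g(z))/[k]_z$.
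\item[(ii)] If $W_2(v)\ge1$, the process can be brought to an end below $v$.
\end{itemize}
\end{obse}

\begin{proof}
Part (i) follows from $[i+1]_z=z[i]_z+1$. In (ii), the numbers $2^{\text{age}-k}$ are at most $1/2$ and have sum at least 1. Taking them in decreasing order, we reach a partial sum of exactly $1/2$. So we can split the chips, adding no new ones, such that the sum is again at least 1 at both children. Repeating this ends all branches within $k$ steps.
\end{proof}

The plan is as follows. At a node $v$ choose $z$ with $W_z(v)=1$. Since $s>g(z)$, the children have total weight greater than 2. If we can split accurately enough, both get weight greater than 1, and we continue with larger values of $z$ until (ii) applies. For $z$ near $\alpha$, the surplus may be far smaller than the weight of any chip. So we have to keep a large supply of chips of many ages at every node.

\subsection{Proof of Theorem \ref{theo:upper}}

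In all steps described below the node is filled up to exactly $s$ chips. We write $n_i=n_i(v)$ for the number of chips of age $i$ at $v$ after filling. In the description of a step, ages are those before the increase.

\emph{The opening.} At all depths below $t_0:=\lceil k/2\rceil$ we split the chips of each age as evenly as possible. A node $v$ of depth $t_0$ then has $n_i=s2^{-i-1}+O(k)$ for $i<t_0$, and $n_{t_0}=s2^{-t_0}+O(1)$. Hence
\[
W_z(v)=(1+o(1))\frac{s}{2z^k}\sum_{i\le k/2}(z/2)^i .
\]
This tends to $e^4(1-e^{-5/2})/5>1$ for $z=2-10/k$, and to $1/(2e)<1$ for $z=2$.

\emph{The main phase.} Whenever we reach a node with $W_2\ge1$, it is a leaf or we finish its subtree by Observation \ref{obse:weights}(ii). The nodes of depth at least $t_0$ outside these subtrees are \emph{active}. Each active node $v$ will have a \emph{parameter} $z_v\in I$, defined by $W_{z_v}(v)=1$. We have just seen that it exists at depth $t_0$.

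Put $h:=\lceil3\log k\rceil$ and $L:=\lceil7k/\log k\rceil$. A chip is \emph{old} if its age is at least $k-h$, and \emph{young} otherwise.

If an active node holds a chip of age $k-1$, we perform a \emph{leaf step}: this chip goes to the left child, and all others go to the right child. Every other step is \emph{ordinary}. An ordinary step is \emph{special} if, for some integer $j\geq 0$, it is the first ordinary step on its branch at depth at least $j\lfloor k/4\rfloor$. An ordinary step at an active node $v$ has to obey four rules.
\begin{itemize}
\item[(R1)] The old chips are dealt alternately left and right, in order of decreasing age.
\item[(R2)] If the step is special, the chips with age in $(0.9k,\,0.9k+L]$ go left, and those with age in $(0.9k+L,\,0.9k+2L]$ go right.
\item[(R3)] There is a $\lambda\in[\frac14,\frac34]$ such that, for each age $i$ not covered by (R1) and (R2), the number of chips of age $i$ going left differs from $\lambda n_i$ by at most $1+n_i/k^2$.
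\item[(R4)] Both children have $z_v$-weight greater than 1.
\end{itemize}
We regard the steps of the opening as ordinary. They obey (R1)--(R3) with $\lambda=\frac12$. The reason for (R2) is that after a leaf step there is room for only one new chip, so one age is almost missing. Rule (R2) creates long runs without leaf steps on every branch.

The proof is now reduced to two propositions.

\begin{prop}\label{prop:shape}
Let $v$ be an active node reached by steps as above. Then the following hold at $v$, for all $z\in I$.
\begin{itemize}
\item[(i)] At most one chip has age at least $k-\frac12\log k$. The old chips, apart from one of largest age, have total $z$-weight at most $0.01$.
\item[(ii)] $n_i=O(s2^{-i})$ for all $i\le k-h$.
\item[(iii)] The chips of age at most $k/4$ have total $z$-weight $\Omega(1)$.
\item[(iv)] There are $L$ consecutive ages $i$ in $[k/3,\,0.8k]$ with $n_i\ge2^{k/10}$.
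\end{itemize}
\end{prop}

\begin{prop}\label{prop:step}
If an active node satisfies (i)--(iv) and holds no chip of age $k-1$, then a step obeying (R1)--(R4) is possible.
\end{prop}

These propositions show that we never get stuck. In a leaf step at $v$, the right child has $z_v$-weight greater than 1 by Observation \ref{obse:weights}(i). Together with (R4), this shows that every active child of $v$ has a parameter, which is strictly larger than $z_v$. The parameter of a node is determined by $(n_1,\dots,n_{k-1})$, so it takes only finitely many values. Hence the active nodes have bounded depth and the process ends. This proves Theorem \ref{theo:upper}, given the two propositions.

\begin{proof}[Proof of Proposition \ref{prop:shape}]
Let $v_0,\dots,v_d=v$ be the branch leading to $v$. We call the step at $v_t$ step $t$. By induction, (i) holds at $v_t$ for all $t<d$; in the opening it is trivial. We use nothing else from the induction hypothesis, so the constants below do not depend on $d$. By the first part of (i), any two leaf steps on the branch are more than $\frac12\log k-1$ steps apart.

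Let $\lambda_t$ be the share of $v_{t+1}$ in step $t$. This is $\lambda$ or $1-\lambda$ in an ordinary step, and $1$ in a leaf step. Put $\Pi(t,t'):=\prod_{t\le\tau<t'}(2\lambda_\tau)$.

\medskip\noindent
{\bf Claim:} $\Pi(t,t')=\Theta(1)$ whenever $0\le t\le t'\le d$ and $t'-t\le k$.

\smallskip\noindent
We begin with the lower bound. For $t_0\le t<d$ let $y_t$ be the $z_{v_t}$-weight of the young chips at $v_t$. A single chip at $v_t$ weighs at most $\frac12+o(1)$, so (i) gives $0.4\le y_t\le1$.

Let $t_0\le t\le d-2$. After ageing, the young and new chips of $v_t$ have total $z_{v_t}$-weight at most $2y_t+O(1/k)$. If step $t$ is not special, $v_{t+1}$ receives a $\lambda_t$-fraction of this weight, up to an error $O(k^{-2})$. All young chips of $v_{t+1}$ arise in this way, and passing to the larger parameter $z_{v_{t+1}}$ lowers their weight. Hence
\[
2\lambda_t\ge\big(1-O(1/k)\big)\,y_{t+1}/y_t .
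\]
In a special step we still have $2\lambda_t\ge\frac12\ge\frac15y_{t+1}/y_t$, and at most six of any $k$ consecutive steps are special. Finally, $2\lambda_t=1$ in the opening and $2\lambda_{d-1}\ge\frac12$. The product telescopes, and we get $\Pi(t,t')=\Omega(1)$.

Next let $b_t\le s$ be the number of chips added in step $t$. Unless step $t-1$ was a leaf step, we have $b_t\ge s/5$. Indeed, $W_2(v_{t-1})<1$ shows that only $O(2^{0.1k})$ chips at $v_{t-1}$ have age above $0.9k$, so $v_t$ receives at most $(\frac34+o(1))s$ chips. Repeated use of (R3) gives, for $i=t'-t\le0.9k$,
\begin{equation}\label{eq:count}
n_i(v_{t'})=\big(1+O(1/k)\big)\,b_t\,2^{-i}\,\Pi(t,t')+O(k).
\end{equation}
For $0.9k<i\le k-h$, the same expression times $4^6$ is an upper bound, since each special step costs a factor of at most 4.

Now we prove the upper bound in the claim. Cutting the interval into three parts, we may assume $t'-t\le0.4k$. We may also assume $t'>t_0$. By the lower bound, $\Pi(t'-i,t')=\Omega(\Pi(t,t'))$ for every $i\in[0.4k,0.5k]$. At least a third of these $i$ satisfy $b_{t'-i}\ge s/5$. So \eqref{eq:count} yields
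\[
1>W_2(v_{t'})\ge\Omega(ks2^{-k})\,\Pi(t,t')-o(1).
\]
As $ks2^{-k}=\Theta(1)$, the claim follows.

\medskip
For $i\le k-h$ we have $s2^{-i}=\Omega(k^2)$. Hence the claim and \eqref{eq:count} give (ii) at every node of the branch. They also give
\begin{equation}\label{eq:rich}
n_i(v)=\Omega(s2^{-i})\quad\text{if $i\le\min(d,\,0.9k)$ and step $d-i-1$ is not a leaf step.}
\end{equation}
This implies (iii).

We turn to (i). By (ii), each step creates $O(k^2)$ old chips. An ordinary step halves the number of the previously old ones, up to rounding, and leaf steps are never consecutive. So every node of the branch holds $O(k^2)$ old chips.

Let $1\le j\le h$. The chips of age at least $k-j$ at $v$ were already old at $v_{d-h+j}$. The chips which were old at that node stay older than all others. Thus each later ordinary step passes on at most half of them, rounded up. All but at most ten of these $h-j$ steps are ordinary. So the number of chips of age at least $k-j$ at $v$ is at most
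\[
\big\lceil O(k^2)\,2^{j-h}\big\rceil\le1+O(2^j/k).
\]
For $j\le\frac12\log k$ this is less than 2. Moreover, the old chips other than one of largest age weigh at most $\sum_{j\le h}O(2^j/k)\,O(2^{-j})=O(h/k)$. This proves (i).

For (iv) we use \eqref{eq:rich}. If $d<k$, no leaf step has occurred, and we take the $L$ ages starting at $\lceil k/3\rceil$. If $d\ge k$, some step $t\in[d-0.75k,\,d-0.45k]$ is special. In this step $v_{t+1}$ received no chip from one of the two intervals in (R2). For every age $a$ in that interval, step $t+k-1-a$ is therefore not a leaf step. These are $L$ consecutive steps between $t$ and $t+0.1k$. The corresponding ages $i$ in \eqref{eq:rich} lie in $[k/3,\,0.8k]$, and (iv) follows.
\end{proof}

The proof of Proposition \ref{prop:step} needs a way to make very small changes of weight when $z$ is close to $\alpha$.

\begin{prop}\label{prop:tune}
Let $|z-\alpha|\le2^{-k/4}$ and $|\xi|\le1$. There is an integer polynomial $R$ of degree at most $L-2$, with coefficients of absolute value at most $2^{o(k)}$, such that
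\[
|R(z)-\xi|\le2^{-k-2}(s-g(z)).
\]
\end{prop}

\begin{proof}
Suppose that $R_0=1,R_1,\dots,R_M$ are integer polynomials with $R_{i+1}(z)\ge R_i(z)/k$ for all $i<M$. Successive division with remainder gives integers $c_i$ with $|c_i|\le k$ and
\[
\Big|\xi-\sum_ic_iR_i(z)\Big|\le R_M(z).
\]
We take $R=\sum_ic_iR_i$ for a suitable sequence. Put $r:=\lceil6k/\log k\rceil$. We have $1/k\le2-z\le3/k$, and so $(2-z)^r\le2^{-5k}$.

\smallskip\noindent
\emph{Case 1:} $|z-\alpha|\ge4^{-k}$. Use the polynomials $(2-X)^i$ with $0\le i\le r$. The error is at most $2^{-5k}$, while $s-g(z)\ge2^{-3k}$ by \eqref{eq:surplus}.

\smallskip\noindent
\emph{Case 2:} $|z-\alpha|<4^{-k}$. Now $A(z)=\alpha^{1-k}+O(k4^{-k})$ lies between $2^{-k}$ and $2^{-k/2}$. Use the polynomials $A(X)^j(2-X)^i$ with $0\le j\le\lceil\sqrt k\,\rceil$ and $0\le i\le r$, in the lexicographic order of $(j,i)$. This sequence is admissible because $A(z)\ge(2-z)^r$. The error is at most $2^{-k^{3/2}/2}$, which is less than $2^{-k-2}\eta$ by Lemma \ref{lemm:gap}.

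\smallskip
In both cases the degree is at most $r+2\lceil\sqrt k\,\rceil\le L-2$, and the coefficients are bounded by $3^rk^{O(\sqrt k)}=2^{o(k)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Let $z$ be the parameter of the node, and let $\Delta:=s-g(z)>0$. In this proof, weights are $z$-weights after ageing. The total weight is $2+\Delta/[k]_z=2+O(1/k)$. For (R4) it is enough to give the left child half of this, with an error of at most $\Delta/(4[k]_z)$.

First apply (R1) and (R2). The oldest chip weighs at most $1/z$, and the other old chips together weigh at most $0.03$. By (ii), the chips covered by (R2) weigh $O(L/k)=o(1)$. So far the left child has weight at most $0.54$ and the right child at most $0.04$. Hence there is a $\lambda\in[0.3,0.6]$ such that sending a $\lambda$-fraction of every remaining age to the left would give an exact split.

For the remaining ages $i>k/4$, round $\lambda n_i$ to the nearest integer. This changes the weight by $O(2^{-h})=O(k^{-3})$. By (iii), we can cancel this error by using a fraction $\lambda'=\lambda+O(k^{-3})$ for the ages $i\le k/4$. Rounding the numbers $\lambda'n_i$ leaves an error $E/[k]_z$ with $|E|=O(2^{k/4})$. This split obeys (R3). If $\Delta\ge2^{k/2}$, we are done.

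Otherwise $|z-\alpha|\le2^{-k/4}$ by \eqref{eq:surplus}. Let $p,\dots,p+L-1$ be the ages given by (iv). Sending $c$ more chips of age $i+1$ and $c$ fewer chips of age $i$ to the left changes the left weight by $cz^{i+1}/[k]_z$. By such exchanges within these $L$ ages we can add $z^{p+1}R(z)/[k]_z$, where $R$ is an integer polynomial of degree at most $L-2$.

Since $p\ge k/3$, we may apply Proposition \ref{prop:tune} with $\xi=-E/z^{p+1}$. The final error is at most $z^{p+1}2^{-k-2}\Delta/[k]_z\le\Delta/(4[k]_z)$. Each of the $L$ ages has at least $2^{k/10}$ chips, of which only $2^{o(k)}$ are moved. So the exchanges are possible and preserve (R3).
\end{proof}

\appendix
\section{The distance from $\sigma_k$ to the next integer}

Let $\hgt$ denote the absolute logarithmic Weil height. We use the following standard facts \cite[Chapter 3]{W}.
\begin{itemize}
\item For nonzero algebraic numbers, $\hgt(\gamma\delta)\le\hgt(\gamma)+\hgt(\delta)$ and $\hgt(1/\gamma)=\hgt(\gamma)$.
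\item A root of a nonzero integer polynomial $P$ has height at most $\ln\|P\|$, where $\|P\|$ is the sum of the absolute values of the coefficients.
\item If a nonzero $P\in\mathbb Z[U,V]$ has degree at most $n$ in $U$ and at most $m$ in $V$, then $\hgt(P(\gamma,\delta))\le n\hgt(\gamma)+m\hgt(\delta)+\ln\|P\|$.
\item (Liouville's inequality) If $\gamma\ne0$ has degree at most $d$, then $\ln|\gamma|\ge-d\hgt(\gamma)$.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{lemm:gap}]
Let $\rho$ be the root of $A$ in $I$. Then $\rho<\alpha$ and $\rho=2-(2+o(1))/k$. Consider the integer quadratic polynomial
\[
B(z):=sA(z)-k(2-z)^2 .
\]
We have $B(\rho)<0$, and \eqref{eq:alpha} gives $B(\alpha)=\eta A(\alpha)\in(0,\eta)$. Since $B'\ge1$ on $I$, there is a root $a\in(\rho,\alpha)$ of $B$ with $\alpha-a\le\eta$. From $A(a)=k(2-a)^2/s=\Theta(2^{-k})$ we get $a-\rho=\Theta(2^{-k}/k)$. Put
\[
X:=\frac a\rho,\qquad Y:=\frac1{\rho^{k-1}A(a)},\qquad u:=\ln X .
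\]
Then $4^{-k}\le u\le2^{-k}$. The numbers $X$ and $Y$ lie in the field $\mathbb Q(\rho,a)$, whose degree is at most 4. As $\hgt(\rho)=O(\log k)$ and $\hgt(a)=O(k)$, we have
\[
\hgt(X)=O(k),\qquad \hgt(Y)=O(k\log k).
\]
The function $z^{k-1}A(z)$ equals 1 at $\alpha$ and has derivative $O(k2^k)$ on $I$. Therefore
\begin{equation}\label{eq:close}
X^{k-1}/Y=a^{k-1}A(a)=1+O(k2^k\eta).
\end{equation}

Let $m$ be a large constant integer, to be fixed below. Put $n:=m\lceil\log k\rceil$ and $N:=mn$. We show that $\eta>4^{-k(N+1)}$ for large $k$, which proves the lemma. Suppose not. Then $\eta\le4^{-k}u^N$. Since $X^{k-1}=1+o(1)$, it follows from \eqref{eq:close} that
\begin{equation}\label{eq:closer}
|Y-X^{k-1}|\le u^N .
\end{equation}

The $N$ integers $t_{ij}:=i+j(k-1)$ with $0\le i<n$ and $0\le j<m$ are distinct and lie in $[0,mk]$. Let $Q$ be the product of their positive differences, so that $1\le Q\le(mk)^{N^2}=e^{o(k)}$. The polynomial
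\[
P(U,V):=Q\sum_{i,j}\frac{U^iV^j}{\prod_{(i',j')\ne(i,j)}(t_{ij}-t_{i'j'})}
\]
has integer coefficients, and $\|P\|=e^{o(k)}$. Now $P(X,X^{k-1})/Q$ is the divided difference of the function $t\mapsto e^{ut}$ at the points $t_{ij}$. By the mean value theorem for divided differences, there is a $t\in[0,mk]$ with
\[
P(X,X^{k-1})=\frac{Q\,u^{N-1}e^{ut}}{(N-1)!}=u^{N-1}e^{o(k)} .
\]
By \eqref{eq:closer}, the number $\gamma:=P(X,Y)$ differs from this by at most $u^Ne^{o(k)}$. As $u\le2^{-k}$, we conclude that $\gamma\ne0$ and
\[
\ln|\gamma|\le-(mn-1)k\ln2+o(k).
\]
On the other hand, Liouville's inequality gives
\[
\ln|\gamma|\ge-4\big(n\hgt(X)+m\hgt(Y)+o(k)\big)\ge-Cnk
\]
for large $k$, where the constant $C$ does not depend on $m$. For $m\ge2C+2$ and large $k$ these two bounds contradict each other.
\end{proof}

\end{document}
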